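\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{ams math}
\usepackage{amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{An Osgood criterion for anomalous dissipation in steady Gaussian flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a necessary and sufficient condition for anomalous dissipation of a passive scalar by steady Gaussian flows in dimension $d\geq3$ whose energy spectrum is $k^{-2}$ up to logarithmic corrections. For the spectrum $k^{-2}(\log\log k)^p$, it occurs almost surely if $p>1$, and almost surely does not if $0\le p\leq 1$. Both directions follow from a change of variables that turns the streamlines into trajectories of a Brownian flow.
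\end{abstract}

\maketitle

\section{Introduction}

Let $u$ be a steady, continuous, divergence-free velocity field on $\T^d=\R^d/\mathbb Z^d$. A scalar carried by $u$, with diffusivity $\kappa>0$, solves
\begin{equation}\label{eq:AD}
\partial_t\rho+u\cdot\nabla\rho=\kappa\Delta\rho,\qquad \rho(0)=f.
\end{equation}
The energy lost by time $T$ is
\begin{equation}\label{eq:energy}
\D_\kappa(f,T):=\kappa\int_0^T\|\nabla\rho(t)\|_{L^2}^2\,\dd t=\frac12\|f\|_{L^2}^2-\frac12\|\rho(T)\|_{L^2}^2 .
\end{equation}
In a turbulent flow this loss is expected to persist as $\kappa\to0$.

\begin{definition}
The field $u$ \emph{dissipates anomalously} if $\limsup_{\kappa\to0}\D_\kappa(f,T)>0$ for some $f\in L^2$ and some $T>0$.
\end{definition}

By the fluctuation-dissipation relation of Drivas and Eyink \cite{DE}, this happens exactly when noisy particles released from a common point fail to stay together as the noise vanishes. In particular, it requires non-uniqueness for
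\begin{equation}\label{eq:ODE}
\dot X=u(X).
\end{equation}

\subsection{Deterministic flows}
When time-dependent fields are designed for the purpose, anomalous dissipation is compatible with H\"older regularity, see for instance \cite{DEIJ,AV}. The exact threshold for such fields is known. A modulus of continuity $\omega$ satisfying Osgood's condition $\int_0\dd r/\omega(r)=\infty$ forces uniqueness of trajectories. This condition is sharp for uniqueness in the continuity equation \cite{CK}, and also for the absence of anomalous dissipation \cite{LLT}.

\subsection{Random flows}
A typical steady field behaves better than its modulus of continuity suggests, because the large scales sweep particles across the small ones. Colombo, Hess-Childs and Rowan found the resulting critical exponent.

\begin{theorem}[\cite{CHR}]\label{thm:CHR}
Let $u=\sum_{j\geq0}u_j$ be a sum of independent fields such that, for $j\geq1$, $u_j$ is centered and has range of dependence $2^{-j}$. Assume that every moment of $2^{(\alpha-k)j}\|\nabla^ku_j\|_{L^\infty}$, $k=0,1,2$, is bounded uniformly in $j$. If $1/2<\alpha<1$, then almost surely every solution of \eqref{eq:ODE} is unique until it reaches a zero of $u$. If $0<\alpha<1/2$ and $d\geq4$, there is a divergence-free field in this class for which uniqueness fails on a set of initial points of positive measure.
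\end{theorem}

The fields in the second statement are built so that only one scale is active at a time. Theorem \ref{thm:CHR} does not say what happens at the transition, or whether the transition is seen by a homogeneous Gaussian field, in which all scales act at once. In dimension two, a steady random field with non-degenerate one-point law never dissipates anomalously \cite{BBDM}. For time-dependent random fields with fixed scaling exponents we refer to \cite{LJR,FM,OU}.

\subsection{The main result}
Fix a radial function $\phi\in C_c^\infty(\{|x|<1\})$ with $\int\phi\neq0$, and set $\ell_j=2^{-j}$. Let $W_j$, $j\geq1$, be independent antisymmetric $d\times d$ matrices whose entries above the diagonal are independent white noises on $\T^d$. We consider
\begin{equation}\label{eq:model}
u=u_0+\sum_{j\geq1}u_j,\qquad u_j=\operatorname{div}\Psi_j,\qquad
\Psi_j(x)=\sigma_j\ell_j^{\frac{3-d}{2}}\int\phi\Big(\frac{x-z}{\ell_j}\Big)W_j(\dd z).
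\end{equation}
Here $u_0$ is any smooth deterministic divergence-free field, possibly zero. The amplitudes satisfy, for some constant $D$,
\begin{equation}\label{eq:sigma}
0<\sigma_j\leq\sigma_{j+1},\qquad \sigma_{2j}\leq D\sigma_j .
\end{equation}
Thus $u_j$ has size $\sigma_j\ell_j^{1/2}$ and varies on the length $\ell_j$. The energy spectrum of $u-u_0$ at wavenumber $k\sim2^j$ is comparable to $\sigma_j^2k^{-2}$. Since $\sigma_j$ grows at most polynomially, all these fields belong to $C^\alpha$ for every $\alpha<1/2$.

\begin{theorem}\label{thm:main}
Let $d\geq3$, and let $u$ be given by \eqref{eq:model}--\eqref{eq:sigma}.
\begin{enumerate}
\item[1.] Suppose that $\sum_j (j\sigma_j^2)^{-1}=\infty$. Then, almost surely, every solution of \eqref{eq:ODE} is unique until it reaches a zero of $u$, the solution from almost every point never reaches one, and $\D_\kappa(f,T)\to0$ for all $f\in L^2$ and $T>0$.
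\item[2.] Suppose that $\sum_j (j\sigma_j^2)^{-1}<\infty$, and let $\kappa_i\to0$ be any sequence. Then, almost surely, for every $T>0$ we have
\[
\limsup_{i\to\infty}\D_{\kappa_i}(f,T)>0
\]
for at least one of the data $f=\cos2\pi x_m$, $f=\sin 2\pi x_m$, $1\leq m\leq d$. Moreover, \eqref{eq:ODE} has more than one solution on $[0,T]$ for a set of initial points of positive measure.
\end{enumerate}
\end{theorem}

The choice $\sigma_j^2=\log^p(j+2)$ gives the example in the abstract. The threshold is therefore not a H\"older exponent, nor even a power of a logarithm. It also differs from the condition $\sum_j\sigma_j^{-2}<\infty$ that one obtains by letting each scale separate particles on its own.

\begin{remark}
The second part concerns the limit superior and at least one of $2d$ explicit data. We make no claim about the limit inferior, about every datum, or about trajectories issued from a zero of $u$.
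\end{remark}

\noindent\textbf{Idea of the proof.}
Away from its zeros, $u$ is locally almost parallel to a fixed direction, and we use the coordinate along that direction as time. As in \cite{CHR}, decorrelation in space then becomes decorrelation in time. A particle crosses an eddy of size $\ell_j$ in time $\ell_j$ and feels a strain $\sigma_j\ell_j^{-1/2}$. So scale $j$ acts like a white-in-time strain of intensity $\sigma_j^2$. Two particles at distance $2^{-N}$ feel all $N$ coarser scales together, with total intensity comparable to
\[
V_N:=N\sigma_N^2 .
\]
An incompressible isotropic Brownian strain in $d-1\geq2$ dimensions has a positive Lyapunov exponent \cite{LJ,BH}. The distance should thus double in time $1/V_N$, and the total time needed to separate is $\sum_N1/V_N$. Brownian flows of this borderline regularity go back to Malliavin \cite{Mal}.

The difficulty is that there is no power of $\ell_j$ to spare. We remove the scales with correctors, as in the single-scale theory \cite{KP}, but adding the correctors produces divergent interactions between scales. We \emph{compose} them instead, starting from the finest scale. The result is a change of variables in the spirit of Zvonkin \cite{Zv}. Its remainder is as large as the Lyapunov exponent, and we show that it averages out. Finally, an energy estimate allows us to discard the diffusion along the flow, which would otherwise spoil the use of a coordinate as time.

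\medskip

\noindent\textbf{Outline of the paper.}
In \S\ref{sec:FDR} we relate dissipation to the dispersion of particles that diffuse only across the flow. In \S\ref{sec:pair} we construct the change of variables and prove the key estimate, Proposition \ref{prop:key}. The two parts of Theorem \ref{thm:main} are deduced in \S\ref{sec:proof}.

\section{Dissipation and pair dispersion}\label{sec:FDR}

The class \eqref{eq:model} is invariant under $u\mapsto-u$. From now on we reverse the sign of $u$ in \eqref{eq:AD}, so that the associated particles follow $+u$. The arguments of this section apply to a fixed realization of the field.

\subsection{The fluctuation-dissipation relation}
Let $\dd X_t=u(X_t)\,\dd t+\sqrt{2\kappa}\,\dd B_t$ with $X_0=x$. Then $\rho(t,x)=\E f(X_t(x))$, and Lebesgue measure is invariant. Hence
\begin{equation}\label{eq:FDR}
\int_{\T^d}\operatorname{Var}f(X_t(x))\,\dd x=\|f\|_{L^2}^2-\|\rho(t)\|_{L^2}^2=2\D_\kappa(f,t).
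\end{equation}
This is the relation of \cite{DE}. It also holds when diffusion acts in some directions only, a form used in \cite{CZD}. We record a standard consequence.

\begin{lemma}\label{lem:unique}
If \eqref{eq:ODE} has a unique solution on $[0,T]$ for almost every initial point, then $\D_\kappa(f,T)\to0$ for every $f\in L^2$.
\end{lemma}

\begin{proof}
For a fixed Brownian path, the curves $X(x)$ are equicontinuous as $\kappa\to0$, and their limit points solve \eqref{eq:ODE}. So they converge to a deterministic curve for almost every $x$. For continuous $f$ the claim follows from \eqref{eq:FDR} by dominated convergence. It extends to $L^2$ because $\D_\kappa(\cdot,T)^{1/2}$ is a seminorm bounded by the $L^2$ norm.
\end{proof}

\subsection{Removing the diffusion along the flow}
Fix a unit vector $e$ and concentric balls $B_r=B(x_0,r)$. The subscript $\perp$ refers to the directions orthogonal to $e$.

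\begin{lemma}\label{lem:compare}
Let $R<1/10$. Along a sequence $\kappa\to0$, let $u^\kappa$ be smooth fields such that $|u^\kappa-e|\leq1/2$ on $B_R$ and $u-u^\kappa=\operatorname{div}\Psi^\kappa$, where $\Psi^\kappa$ is antisymmetric and $\|\Psi^\kappa\|_{L^\infty}=o(\kappa)$. Let $\hat X,\hat X'$ be independent solutions of
\begin{equation}\label{eq:hatX}
\dd\hat X_t=u^\kappa(\hat X_t)\,\dd t+\sqrt{2\kappa}\,\dd B^\perp_t,\qquad \hat X_0=x.
\end{equation}
Suppose that $\D_\kappa(f,T)\to0$ for the $2d$ data of Theorem \ref{thm:main}, and set $t_*=\min(T,R/20)$. Then $\sup_{t\leq t_*}|\hat X_t-\hat X_t'|\to0$ in measure, with respect to $x\in B_{R/8}$ and the two noises.
\end{lemma}

\begin{proof}
By \eqref{eq:FDR}, the distance between two independent copies of $X_T(x)$ tends to zero in mean square. By \eqref{eq:FDR} again, $\D_\kappa(f,T)\to0$ for every smooth $f$.

Take $f\in C_c^\infty(B_{R/2})$. The function $\vartheta(t,x)=\E f(\hat X_t(x))$ solves $\partial_t\vartheta=u^\kappa\cdot\nabla\vartheta+\kappa\Delta_\perp\vartheta$. So does $\partial_t\vartheta$, since the field is steady. Therefore $\|\partial_t\vartheta(t)\|_{L^2}$ and $\kappa\int_0^{t_*}\|\nabla_\perp\vartheta\|_{L^2}^2$ are bounded uniformly in $\kappa$.

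Choose $\zeta\in C_c^\infty(B_R;[0,1])$ equal to one on $B_{3R/4}$. For $t\leq t_*$ the drift cannot carry a particle from $\operatorname{supp}\nabla\zeta$ to $B_{R/2}$, so $\vartheta\to0$ uniformly on $\operatorname{supp}\nabla\zeta$. Hence $\varphi=\zeta\vartheta$ satisfies
\[
\partial_t\varphi=u^\kappa\cdot\nabla\varphi+\kappa\Delta_\perp\varphi+g,\qquad \|g\|\to0,
\]
where $\|\cdot\|$ is the norm of $L^2((0,t_*)\times\T^d)$. We multiply by $\partial_e\varphi$ and integrate. The diffusion term drops out and $u^\kappa\cdot e\geq1/2$ on $B_R$, so
\[
\|\partial_e\varphi\|\leq 2\|\partial_t\varphi\|+2\|g\|+\|\nabla_\perp\varphi\|.
\]
It follows that $\kappa\|\nabla\varphi\|^2$ is bounded. For $t\leq t_*$, the energy estimate for $\rho-\varphi$ gives
\[
\tfrac12\|(\rho-\varphi)(t)\|_{L^2}^2\leq2\kappa\|\nabla\rho\|\|\nabla\varphi\|+\|\Psi^\kappa\|_{L^\infty}\|\nabla\varphi\|\|\nabla(\rho-\varphi)\|+\|g\|\|\rho-\varphi\| .
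\]
Every term on the right tends to zero. Consequently
\[
\|\vartheta(t)\|_{L^2}\geq\|\varphi(t)\|_{L^2}\geq\|f\|_{L^2}-o(1),
\]
and \eqref{eq:FDR} for $\hat X$ shows that $\int\operatorname{Var}f(\hat X_t(x))\,\dd x\to0$.

Now choose $f$ equal to a coordinate function on $B_{R/4}$. Particles started in $B_{R/8}$ remain in $B_{R/4}$ up to time $t_*$ with probability tending to one. This proves the claim for each fixed $t$. The supremum follows because the paths are uniformly Lipschitz up to a vanishing noise.
\end{proof}

\section{The separation of two particles}\label{sec:pair}

We write $u^j=u_0+\dots+u_j$ for the truncated field and $n=d-1$. The letters $c,C$ denote positive constants depending only on $d,\phi,D$. A small constant $\eta$, with the same dependence, will be fixed in the proof of Proposition \ref{prop:key}.

\subsection{Local frames}
A \emph{frame} consists of a center $x_0$, a radius $R<1/10$, a reference velocity $ae$ with $a>0$ and $|e|=1$, and a large integer $j_0$. The first three are taken from fixed countable dense sets. Dividing $u$ by $a$ only rescales $t$, $\kappa$ and the $\sigma_j$, and the law of each $u_j$ is locally isotropic. We may therefore take $a=1$ and $e=e_1$, identify $B_{3R}$ with a Euclidean ball, and write $x=(s,y)\in\R\times\R^n$.

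The letter $A$ denotes an exponent which may change from line to line. It may depend on $a$ and on the sequence $(\sigma_j)$, but not on $j_0$ or on the parameters $J,N,\kappa$ below. We require $j_0$ to be so large that
\begin{equation}\label{eq:j0}
\sum_{j\geq j_0}j^A\ell_j^{1/6}\leq\eta R
\end{equation}
for the finitely many values of $A$ that occur.

After translating $W_j$ by $3\ell_je_1$, we have
\[
u_j(x)=\int K_j(x-z)W_j(\dd z),\qquad K_j(x)=\sigma_j\ell_j^{\frac{1-d}2}K(x/\ell_j),
\]
where $K$ is smooth and supported in the unit ball centered at $3e_1$. Let $\F_s$ be generated by $u^{j_0-1}$, by the noises $W_j$, $j\geq j_0$, on $B_{3R}\cap\{z_1\leq s\}$, and by the Brownian motions of the particles up to time $s$. The translation has the effect that $u_j$ is $\F_s$-measurable on $\{x_1\leq s+2\ell_j\}$.

For $|v-e_1|\leq1/2$ and $\xi\in\R^d$, put $\pi_v\xi=(\xi_\perp-\xi_1v_\perp/v_1)/v_1$. We define
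\[
L_j(x,v)=\int_0^\infty\pi_vK_j(x+hv/v_1)\,\dd h,\qquad
\hat\chi_j(x,v)=\int_{z_1\leq x_1}L_j(x-z,v)W_j(\dd z).
\]
The corrector $\hat\chi_j(s,\cdot)$ depends only on the noise in $\{s-4\ell_j\leq z_1\leq s\}$. Since $(v/v_1)\cdot\nabla L_j=-\pi_vK_j$, its It\^o differential in $s$, at fixed $y$ and $v$, is
\begin{equation}\label{eq:dchi}
\dd\hat\chi_j=-\Big(\pi_vu_j+\frac{v_\perp}{v_1}\cdot\nabla_y\hat\chi_j\Big)\dd s+\hat\Gamma_j(y,v)\,\dd W_j .
\end{equation}
The last term stands for $\int_{\R^n}L_j((0,y-z),v)W_j(\dd s,\dd z)$. By scaling, the Hilbert--Schmidt norms of its coefficient satisfy
\begin{equation}\label{eq:Gamma}
\|\nabla_y^k\partial_v^m\hat\Gamma_j\|\leq C\sigma_j\ell_j^{1-k},\qquad k+m\leq4.
\end{equation}

Let $\G$ be the event that the following bounds hold on $B_{2R}$, for all $j\geq j_0$, $k+m\leq4$ and $|v-e_1|\leq1/2$:
\begin{gather}
|\nabla^ku_j|\leq j\sigma_j\ell_j^{1/2-k},\qquad
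|\nabla_y^k\partial_v^m\hat\chi_j|+\ell_j^{1/3}[\nabla_y^k\partial_v^m\hat\chi_j]_{1/3}\leq j\sigma_j\ell_j^{3/2-k},\label{eq:good1}\\
|u^{j_0-1}-e_1|\leq\eta/2,\qquad |\nabla^ku^{j_0-1}|\leq j_0^2\sigma_{j_0}\ell_{j_0}^{1/2-k}\quad(k\geq1).\label{eq:good2}
\end{gather}
Here $[\,\cdot\,]_{1/3}$ is the H\"older seminorm in $s$, over increments of length at most $4\ell_j$.

On a cube of side $\ell_j$, the fields in \eqref{eq:good1} are rescalings of fixed Gaussian fields, which are smooth in $(y,v)$ and H\"older of every order below $1/2$ in $s$. By Fernique's theorem and a union bound over cubes, \eqref{eq:good1} fails at scale $j$ with probability at most $C2^{dj}e^{-cj^2}$. It therefore holds almost surely for all large $j$. The same argument applies on the whole torus to $u_j$ and its derivatives, and gives $\|\Psi_j\|_{L^\infty}\leq j\sigma_j\ell_j^{3/2}$ for large $j$. Since $u$ is continuous, we conclude:
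\begin{equation}\label{eq:cover}
\text{a.s., every $x$ with $u(x)\neq0$ lies in the ball $B_{R/8}$ of a frame for which $\G$ holds.}
\end{equation}

\subsection{The change of variables}
Fix a frame, a truncation level $J\geq j_0$, and $\kappa\geq0$. Let $b^j=u^j_\perp/u^j_1$. When parametrized by its first coordinate, a solution of \eqref{eq:hatX} with drift $u^J$ becomes a solution of
\begin{equation}\label{eq:Y}
\dd Y_s=b^J(s,Y_s)\,\dd s+\big(2\kappa/u_1^J(s,Y_s)\big)^{1/2}\dd B_s .
\end{equation}
Consider two adapted solutions $Y,Y'$, driven by independent Brownian motions, from a stopping time $s_0$ on.

Let $\tau\geq s_0$ be the first time at which either particle leaves $B_R$, or at which \eqref{eq:good1}--\eqref{eq:good2} fail on the revealed region. This region is $\{x_1\leq s+2\ell_j\}$ for $u_j$, it is $\{x_1\leq s\}$ for $\hat\chi_j$, and it is all of $B_{2R}$ for $u^{j_0-1}$. Then $\tau$ is a stopping time, and on $\G$ it is just the exit time from $B_R$. The estimates below are for $s_0\leq s\leq\tau$. In this range $|u^j-e_1|\leq\eta$ for all $j\geq j_0-1$.

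We evaluate each corrector at the velocity of the coarser scales:
\[
\chi_j(s,y)=\hat\chi_j\big(s,y,u^{j-1}(s,y)\big),\qquad \Gamma_j(s,y)=\hat\Gamma_j\big(y,u^{j-1}(s,y)\big).
\]
From now on $\nabla$ acts on $y$ when applied to these fields. For $1\le k\le 4$, the derivatives of order $k$ of $u^{j-1}$ are bounded by $j^A\ell_j^{1/2-k}$. Hence
\begin{equation}\label{eq:chi}
|\nabla^k\chi_j|+\ell_j^{1/3}[\nabla^k\chi_j]_{1/3}\leq j^A\ell_j^{3/2-k},\qquad k\leq3.
\end{equation}
Write $\dd\chi_j=\dot\chi_j\,\dd s+\Gamma_j\,\dd W_j$. The error made in removing scale $j$ is
\[
R_j(s,y):=b^j+\dot\chi_j+(\nabla\chi_j)b^j-b^{j-1}(s,y+\chi_j).
\]

\begin{lemma}\label{lem:R}
We can write $R_j=Q_j+E_j$, where
\[
|\nabla^kQ_j|\leq j^A\ell_j^{1-k}\quad(k\leq2),\qquad |E_j|\leq j^A\ell_j,\qquad|\nabla E_j|\leq j^A\ell_j^{1/2}.
\]
Moreover, let $h=4\ell_j$. On $\{s_0\le s-h<\tau\}$ and conditionally on $\F_{s-h}$, each entry of $\nabla Q_j(s,y)$ is a centered Gaussian polynomial of degree at most two, with variance at most $j^A$.
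\end{lemma}

\begin{proof}
Let $v=u^{j-1}$, $\beta=b^{j-1}$ and $q=\pi_vu_j$. Then $b^j-\beta=q/(1+u_{j,1}/v_1)$. By \eqref{eq:dchi} and the chain rule,
\[
R_j=(b^j-\beta-q)+(\nabla\chi_j)(b^j-\beta)+\partial_v\hat\chi_j\,(\partial_s+\beta\cdot\nabla)v-\big(\beta(s,y+\chi_j)-\beta(s,y)\big).
\]
Expanding each term gives $R_j=Q_j^0+E_j^0$, with
\[
Q_j^0=-\frac{u_{j,1}}{v_1}\,q+(\nabla_y\hat\chi_j)\,q+\partial_v\hat\chi_j\,(\partial_s+\beta\cdot\nabla)v-(\nabla\beta)\chi_j .
\]
Up to factors $j^A$, the quantities $u_j$, $\hat\chi_j$ and $\nabla v$ have sizes $\ell_j^{1/2}$, $\ell_j^{3/2}$ and $\ell_j^{-1/2}$, and each $y$-derivative costs $\ell_j^{-1}$. So $Q^0_j$ has size $\ell_j$.

The remainder $E_j^0$ consists of terms of the types $O(|u_j|^3)$, $\nabla\chi_j\,O(|u_j|^2)$, $\partial_v\hat\chi_j(\nabla v)q$ and $O(|\nabla^2\beta||\chi_j|^2)$. Each has size $\ell_j^{3/2}$ and gradient of size $\ell_j^{1/2}$.

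Since $2\ell_{j-1}=h$, the field $v$ and its derivatives at time $s$ are $\F_{s-h}$-measurable. They satisfy the above bounds when $s-h<\tau$. On the other hand, $u_j(s,\cdot)$ and $\hat\chi_j(s,\cdot)$ are independent of $\F_{s-h}$. The last two terms of $Q_j^0$ are linear in $W_j$, hence conditionally centered. The first two are quadratic in $W_j$. By translation invariance their conditional mean is $\mu_j(v(s,y))$, where $\mu_j$ is a deterministic function whose derivatives of order at most two are bounded by $j^A\ell_j$. The gradient of $\mu_j(v(s,y))$ is therefore at most $j^A\ell_j^{1/2}$. We set $Q_j=Q_j^0-\mu_j(v)$ and $E_j=E_j^0+\mu_j(v)$. The variance bound follows by scaling.
\end{proof}

We now remove the scales one after the other, setting
\[
Y^J=Y,\qquad Y^{j-1}=Y^j+\chi_j(s,Y^j),\qquad j_0\leq j\leq J.
\]
We do the same for $Y'$, and mark the corresponding quantities with a prime. Define
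\[
w^j=Y^j-Y'^j,\qquad w=w^{j_0-1},\qquad P_j=\prod_{i=j_0}^{j-1}\big(I+\nabla\chi_i(s,Y^i)\big),
\]
with $i$ increasing from left to right. By the mean value theorem, $w=\bar P_jw^j$. Here $\bar P_j$ is the analogous product over $j_0\leq i\leq j$, with $\nabla\chi_i$ averaged over the segment $[Y'^i,Y^i]$. From \eqref{eq:j0} and \eqref{eq:chi},
\begin{equation}\label{eq:P}
|P_j-I|+|\bar P_j-I|\leq C\eta,\qquad |P_j-P_j'|\leq j^A\ell_j^{-1/2}|w|,\qquad |Y^j-Y|\leq j^A\ell_j^{3/2}.
\end{equation}
In particular $|w|$ and $|Y-Y'|$ agree up to a factor of two.

\begin{lemma}\label{lem:SDE}
The corrected separation solves
\begin{equation}\label{eq:w}
\dd w=\sum_{j=j_0}^JP_j\big(Q_j(s,Y^j)-Q_j(s,Y'^j)\big)\dd s+\sum_{j=j_0}^JG_j\,\dd W_j+\dd M+r\,\dd s,
\end{equation}
with the following properties.
\begin{enumerate}
\item[(i)] $M$ is a martingale driven by $B,B'$, with covariance rate $4\kappa(I+O(\eta))$.
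\item[(ii)] $|r|\leq C_0|w|+J^A\kappa\ell_J^{-1/2}$, where $C_0$ depends on the frame but not on $J$ or $\kappa$.
\item[(iii)] $\|G_j\|\leq C\sigma_j\min(|w|,\ell_j)$. If $|w|\leq\eta\ell_j$, then for a constant $\mu=\mu(d,\phi)>0$,
\[
G_jG_j^*=\sigma_j^2\big(S(w)+O(\eta|w|^2)\big),\qquad S(w)=\mu\big((n+1)|w|^2I-2w\otimes w\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\dd Y^j=b^j(s,Y^j)\,\dd s+\dd Z^j$. By downward induction, the martingale part of $Z^j$ is driven by $B$ and by the $W_i$ with $i>j$. It has no covariation with $W_j$. The It\^o--Wentzell formula \cite[Theorem 3.3.1]{Kun} therefore gives
\[
\dd Z^{j-1}=R_j\,\dd s+\Gamma_j\,\dd W_j+(I+\nabla\chi_j)\,\dd Z^j+\tfrac12\nabla^2\chi_j:\dd\langle Z^j\rangle,
\]
with all fields evaluated at $(s,Y^j)$. Iterating, we obtain
\[
\dd Y^{j_0-1}=b^{j_0-1}(s,Y^{j_0-1})\,\dd s+\sum_jP_j\Big(R_j\,\dd s+\Gamma_j\,\dd W_j+\tfrac12\nabla^2\chi_j:\dd\langle Z^j\rangle\Big)+P_{J+1}\,\dd Z^J .
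\]
We subtract the same identity for $Y'$. The last term gives $M$, and (i) follows from \eqref{eq:P}.

The field $b^{j_0-1}$ is Lipschitz. By Lemma \ref{lem:R} and \eqref{eq:P}, the terms $(P_j-P_j')R_j$ and $P_j(E_j(s,Y^j)-E_j(s,Y'^j))$ are at most $j^A\ell_j^{1/2}|w|$.

The rate $\dd\langle Z^j\rangle/\dd s$ is the sum of a term of size $O(\kappa)$ and of the matrices $\Gamma_i\Gamma_i^*$, $i>j$, conjugated by partial products of the kind in \eqref{eq:P}. The first part contributes at most $j^A\kappa\ell_j^{-1/2}$ to the drift. By \eqref{eq:Gamma}, the second part has size $j^A\ell_j^2$, and its values for the two particles differ by at most $j^A\ell_j|w|$. By \eqref{eq:chi} and \eqref{eq:P}, it contributes at most $j^A\ell_j^{1/2}|w|$ to the difference of the drifts. Summing over $j$ proves (ii).

Finally, $G_j=P_j\Gamma_j(s,Y^j)-P_j'\Gamma_j(s,Y'^j)$. The bound on $\|G_j\|$ follows from \eqref{eq:Gamma} and \eqref{eq:P}. If $|w|\leq\eta\ell_j$, Taylor's formula and \eqref{eq:j0} give
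\[
G_j=w\cdot\nabla_y\hat\Gamma_j(Y'^j,e_1)+O(\eta\sigma_j|w|).
\]
The kernel $L_j((0,y),e_1)$ is the integral of $K_{j,\perp}$ over the $s$-axis, and the $s$-derivatives in $\operatorname{div}\Psi_j$ integrate to zero. What remains has the form \eqref{eq:model} in dimension $n$, with the nonzero radial profile $\bar\phi(y)=\int\phi(s,y)\,\dd s$. The covariance of the leading term is thus a positive multiple of
\[
\sigma_j^2\int_{\R^n}(k\cdot w)^2\big(|k|^2I-k\otimes k\big)|\widehat{\bar\phi}(k)|^2\,\dd k .
\]
On the unit sphere, $(k\cdot w)^2$ has mean $|w|^2/n$, and $(k\cdot w)^2k\otimes k$ has mean $(|w|^2I+2w\otimes w)/(n(n+2))$. This gives $S(w)$.
\end{proof}

\subsection{The growth rate of the separation}
For $\eps>0$ we write $|w|_\eps=(|w|^2+\eps^2)^{1/2}$.

\begin{proposition}\label{prop:key}
For each frame there is $N_*$ with the following property. Let
\[
J\geq N\geq N_*,\qquad 0\leq\kappa\leq\ell_J^{4/3},\qquad \eps=\max\big(2^{-6N},\sqrt{\kappa/V_N}\big).
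\]
Then for $s_0\leq s\leq\tau$,
\[
\log|w_s|_\eps=\log|w_{s_0}|_\eps+\int_{s_0}^s\lambda_{s'}\,\dd s'+m_s+e_s,
\]
where $m$ is a continuous martingale vanishing at $s_0$, and:
\begin{enumerate}
\item[(a)] $|\lambda_s|+\dd\langle m\rangle_s/\dd s\leq CV_N$;
\item[(b)] $\lambda_s\geq cV_N$ whenever $|w_s|\leq2^{-N}$ and either $|w_s|\geq\eps$ or $\kappa=\eps^2V_N$;
\item[(c)] $\sup_{s_0\le s\le\tau}|e_s|\leq\sqrt N$ outside an event of probability $e^{-N^2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We apply It\^o's formula to \eqref{eq:w}. Let $\lambda$ be the second-order term, and let $e$ collect the contributions of $r$ and of the $Q_j$. The gradient and the Hessian of $\log|w|_\eps$ are bounded by $|w|_\eps^{-1}$ and $C|w|_\eps^{-2}$. So (a) follows from
\[
\sum_j\sigma_j^2\min(1,\ell_j^2/\eps^2)+\kappa/\eps^2\leq CV_N .
\]

\medskip\noindent\textbf{Positivity of the drift.}
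Put $x=\eps^2/|w|_\eps^2\in(0,1]$. A covariance rate $S$ contributes $\frac12\operatorname{tr}S/|w|_\eps^2-w\cdot Sw/|w|_\eps^4$ to $\lambda$. We have
\[
\operatorname{tr}S(w)=\mu(n+2)(n-1)|w|^2,\qquad w\cdot S(w)w=\mu(n-1)|w|^4 .
\]
Hence each scale with $|w|\leq\eta\ell_j$ contributes at least
\[
\Big(\frac{\mu n(n-1)}2-C\eta\Big)\sigma_j^2(1-x)\geq c\sigma_j^2(1-x)
\]
if $\eta$ is small. This is where we use $d\geq3$.

Let $\nu=\min(J,\lfloor\log_2(1/|w|)\rfloor)\geq N$. By \eqref{eq:sigma}, these scales contribute at least $c\nu\sigma_\nu^2(1-x)$ in total. By Lemma \ref{lem:SDE}(iii), the other scales contribute at most $C_\eta\sigma_\nu^2(1-x)$ in absolute value, which is negligible for large $N$. The martingale $M$ contributes at least $(\kappa/\eps^2)(4x^2-C\eta x)$. Thus
\[
\frac{\lambda}{V_N}\geq c(1-x)+\frac{4\kappa}{\eps^2V_N}\,x^2-C\eta .
\]
Under the assumptions of (b), either $x\leq1/2$ or $\kappa=\eps^2V_N$. Fixing $\eta$ small enough proves (b).

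\medskip\noindent\textbf{The error terms that need no averaging.}
The time interval has length less than one, and
\[
J^A\kappa\ell_J^{-1/2}/\eps\leq J^A\sqrt{V_N}\,\ell_J^{1/6}\leq1 .
\]
So $r$ contributes at most $C_0+1$ to $e$. The $Q_j$ with $j>7N$ contribute at most $\sum_{j>7N} j^A\ell_j/\eps\leq1$.

Set $\omega=w/|w|_\eps$ and $Y_\theta^j=\theta Y^j+(1-\theta)Y'^j$. Each remaining scale contributes
\begin{equation}\label{eq:Ij}
I_j(s)=\int_{s_0}^s\!\int_0^1H_j(s'):\nabla Q_j(s',Y_\theta^j(s'))\,\dd\theta\,\dd s',\qquad H_j=P_j^T\omega\otimes\bar P_j^{-1}\omega .
\end{equation}
The integrand is at most $j^A$. Let $j_1=\lceil A_1\log_2N\rceil$, with $A_1$ to be chosen below. The scales $j<j_1$ contribute at most $j_1^{A+1}=o(\sqrt N)$.

\medskip\noindent\textbf{The error terms that need averaging.}
Fix $j$ with $j_1\leq j\leq\min(J,7N)$, and let $h=4\ell_j$. We first show that the arguments in \eqref{eq:Ij} can be predicted a time $h$ in advance.

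By \eqref{eq:w} and It\^o's formula, the drift and the quadratic variation rate of $\omega$ are at most $N^A$. We use the exponential martingale inequality and a union bound over the intervals of a grid of mesh $h$. Outside an event of probability $e^{-2N^2}$, on every interval of length $h$:
\begin{itemize}
\item $\omega$ oscillates by at most $N^A\sqrt h$;
\item the noise term in \eqref{eq:Y} oscillates by at most $N^2\sqrt{\kappa h}\leq N^Ah^{7/6}$, for both particles.
\end{itemize}
We work outside this event. Then $Y$ moves by at most $N^Ah$ in time $h$. Over such a distance $b^J$ varies by at most $N^Ah^{1/2}$, by \eqref{eq:good1}. Define
\[
\hat Y(s)=Y_{s-h}+h\,b^J(s-h,Y_{s-h}),
\]
and define $\hat Y'$ and $\hat Y_\theta$ correspondingly. Together with \eqref{eq:P}, the preceding bounds give
\begin{equation}\label{eq:pred1}
|Y_\theta^j(s)-\hat Y_\theta(s)|\leq N^Ah^{7/6}.
\end{equation}
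Next, by \eqref{eq:chi} and downward induction on $i\leq j$, the increment of $Y^i$ over time $h$ is at most $N^A(h+\ell_i^{7/6}h^{1/3})$, and likewise for $Y'^i$. By \eqref{eq:chi} again, the increment of $\nabla\chi_i$, at any point of the moving segment $[Y'^i,Y^i]$, is at most $N^Ah^{1/3}$. Therefore
\begin{equation}\label{eq:pred2}
|H_j(s)-H_j(s-h)|\leq N^Ah^{1/3}.
\end{equation}

Now set
\[
\xi_s=\mathbf 1_{\{s_0\leq s-h<\tau\}}\int_0^1H_j(s-h):\nabla Q_j(s,\hat Y_\theta(s))\,\dd\theta .
\]
By \eqref{eq:pred1}, \eqref{eq:pred2} and the bound $|\nabla^2Q_j|\leq j^A\ell_j^{-1}$,
\[
\Big|I_j(s)-\int_{s_0}^s\xi_{s'}\,\dd s'\Big|\leq N^Ah^{1/6}\qquad(s_0\le s\le\tau).
\]

The variable $\xi_s$ is $\F_s$-measurable. By Lemma \ref{lem:R} and Gaussian hypercontractivity, $\E[\xi_s\mid\F_{s-h}]=0$ and $\|\xi_s\|_{L^p}\leq pj^A$ for $p\geq2$. For each $\varsigma\in[0,h)$, the sums $\sum_k\xi_{\varsigma+kh}$ thus form a martingale with at most $C/h$ nonzero terms. Burkholder's inequality, integrated over $\varsigma$, gives
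\[
\Big\|\sup_s\Big|\int_{s_0}^s\xi_{s'}\,\dd s'\Big|\Big\|_{L^p}\leq Cp^2j^A\sqrt h .
\]
We take $p=2N^2$ and apply Markov's inequality. Altogether, $\sup_s|I_j(s)|\leq N^A\ell_j^{1/6}$ outside an event of probability $2e^{-2N^2}$. This exponent $A$ does not depend on $A_1$. We choose $A_1$ so that $\sum_{j\geq j_1}N^A\ell_j^{1/6}\leq1$, and a union bound over the at most $7N$ scales proves (c).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Proposition \ref{prop:key} says that the separation passes from $2^{-2N}$ to $2^{-N}$ in a time of order $N/V_N=\sigma_N^{-2}$. By Cauchy condensation,
\begin{equation}\label{eq:cond}
\sum_j\frac1{j\sigma_j^2}=\infty\quad\Longleftrightarrow\quad\sum_{N\text{ a power of }2}\sigma_N^{-2}=\infty .
\end{equation}

\subsection{The divergent case}
Solutions of \eqref{eq:ODE} need not be adapted. We reach all of them by a discretization argument of the kind introduced by Davie \cite{Dav}. In a frame, on $\G$, they are graphs of solutions of $\dd Y/\dd s=b(s,Y)$, where $b=u_\perp/u_1$.

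\begin{lemma}\label{lem:all}
For each frame there is $c_0>0$ such that, almost surely on $\G$, the following holds for all large $N$. Let $Y,Y'$ be any two solutions of $\dd Y/\dd s=b(s,Y)$ with $|Y-Y'|\leq2^{-2N}$ at a time $s_*$. Then $|Y-Y'|\leq2^{-N}$ on $[s_*,s_*+c_0\sigma_N^{-2}]$, as long as both graphs stay in $B_{R/4}$.
\end{lemma}

\begin{proof}
Take $\kappa=0$ and $J=4N$, and let $c_0$ be so small that $c_0\sigma_N^{-2}\leq R/8$ for all $N$. By Proposition \ref{prop:key}(a), the martingale $m$ exceeds $N/10$ within time $c_0\sigma_N^{-2}$ with probability at most $e^{-cN/c_0}$. Together with (c), this gives the following for small $c_0$. Two adapted solutions $Z,Z'$ of \eqref{eq:Y} starting in $B_{3R/4}$ satisfy on $\G$
\begin{equation}\label{eq:stab}
|Z_s-Z_s'|\leq2^{N/2}\big(|Z_{s_0}-Z'_{s_0}|+2^{-6N}\big),\qquad s_0\leq s\leq s_0+c_0\sigma_N^{-2},
\end{equation}
outside an event of probability $e^{-cN/c_0}+e^{-N^2}$.

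Let $h=2^{-4N}$. Consider the grid in $B_{R/2}$ with mesh $h$ in $s$ and mesh $2^{-6N}$ in $y$, and the solutions of \eqref{eq:Y} issued from its points. We apply \eqref{eq:stab} to every pair of them issued at equal or consecutive grid times, taking for $s_0$ the later time. There are at most $2^{CN}$ such pairs. If $c_0$ is small, the Borel--Cantelli lemma shows that \eqref{eq:stab} holds for all of them once $N$ is large.

Let $s_1<s_2<\cdots$ be the grid times after $s_*$. Let $Z^k$ be issued at time $s_k$ from a grid point nearest to $Y(s_k)$. On $[s_k,s_{k+1}]$ we have $|Y-Z^k|\leq Ch$. Since $h=\ell_J$, \eqref{eq:good1} then gives $|b(s,Y)-b^J(s,Z^k)|\leq N^Ah^{1/2}$. Therefore
\[
|Z^k(s_{k+1})-Z^{k+1}(s_{k+1})|\leq N^A2^{-6N}.
\]
We apply \eqref{eq:stab} to each of the at most $1/h$ consecutive pairs and sum. This yields $|Y-Z^1|\leq N^A2^{-3N/2}$ from time $s_1$ on. The same holds for $Y'$ and $Z'^1$. One more application of \eqref{eq:stab} gives $|Z^1-Z'^1|\leq C2^{-3N/2}$, and the lemma follows.
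\end{proof}

\noindent\textbf{Uniqueness away from the zeros.}
Assume that the series diverge, and let $Y,Y'$ coincide at time $s_*$. Take large powers of two $N_0<N_1$, and apply Lemma \ref{lem:all} successively with $N=N_1,N_1/2,\dots,N_0$. As long as the graphs stay in $B_{R/4}$, we obtain $|Y-Y'|\leq2^{-N_0}$ for a time $c_0\sum\sigma_N^{-2}$, where the sum runs over these values of $N$. Let $N_1\to\infty$, and then $N_0\to\infty$. By \eqref{eq:cond}, the graphs coincide.

The time parametrization is then determined by $\dot s=u_1(s,Y(s))>0$. By \eqref{eq:cover}, solutions of \eqref{eq:ODE} are locally unique at every point where $u\neq0$. Backward uniqueness follows by considering $-u$.

\medskip\noindent\textbf{Almost every trajectory avoids the zeros.}
This step uses only incompressibility and the smallness of the zero set, as in \cite{CHR}. The variable $u(x)$ has a density bounded uniformly in $x$, so $\E|\{|u|<\delta\}|\leq C'\delta^d$. By Fatou's lemma, almost surely $|\{|u|<\delta\}|=O(\delta^d)$ along some sequence $\delta\to0$.

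Let $\mathcal H$ be the closed set of points from which a zero is reached by time $T$. Since $u\in C^{2/5}$, a trajectory going from $\{|u|\geq\delta\}$ to a zero must travel a distance at least $c'\delta^{5/2}$ inside $\{|u|<\delta\}$. It therefore spends a time at least $c'\delta^{3/2}$ in this open set. Until it reaches the zero it is unique, so it is the limit of the trajectories of the smooth fields $u^J$. Their flows preserve volume, and Fatou's lemma gives
\[
c'\delta^{3/2}\,|\mathcal H\cap\{|u|\geq\delta\}|\leq T\,|\{|u|<\delta\}| .
\]
Letting $\delta\to0$ along the above sequence shows that $|\mathcal H|=0$. Lemma \ref{lem:unique} now completes the proof of the first part of Theorem \ref{thm:main}.

\subsection{The convergent case}
Assume that the series converge. Fix $T>0$ and a frame. For small $\kappa$, let
\[
J=\big\lfloor\tfrac34\log_2(1/\kappa)\big\rfloor,
\]
and let $N_1$ be the power of two with $2^{-8N_1}\leq\kappa<2^{-4N_1}$. Then $J\geq N_1$ and $\kappa\leq\ell_J^{4/3}$. Start $Y$ and $Y'$ from the same point $x\in B_{R/8}$, and fix a power of two $N_0\geq N_*$.

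\medskip\noindent\textbf{The particles separate.}
For $N=N_1,N_1/2,\dots,N_0$, let stage $N$ start when the previous stage ends, and end when $|w|$ first reaches $2^{-N}$. During stage $N$ we use Proposition \ref{prop:key}, with $s_0$ the beginning of the stage.

By (a) and the exponential martingale inequality, outside an event of probability $e^{-c'N}$ we have $m_s\geq-\frac c2V_N(s-s_0)-N$ for all $s$. Here $c$ is the constant in (b). Hence, outside an event of probability $2e^{-c'N}$, and as long as $s\le\tau$ and the conditions in (b) hold,
\begin{equation}\label{eq:grow}
\log|w_s|_\eps\geq\log|w_{s_0}|_\eps+\tfrac c2V_N(s-s_0)-2N\log2 .
\end{equation}

These conditions hold throughout the stage. This is clear if $\kappa=\eps^2V_N$, which is the case in the first stage. Otherwise $\eps=2^{-6N}$ and $|w_{s_0}|=2^{-2N}$. Then \eqref{eq:grow} keeps $|w_s|_\eps$ above $2^{-4N}$, so $|w_s|$ cannot fall to $\eps$.

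Since $|w_{s_0}|_\eps\geq2^{-6N}$, \eqref{eq:grow} shows that the stage lasts at most $CN/V_N=C\sigma_N^{-2}$, unless $\tau$ comes first. All the stages together last at most
\[
\Delta(N_0)=C\sum_{N\geq N_0,\ N\text{ a power of }2}\sigma_N^{-2}.
\]
This bound does not depend on $\kappa$, and it tends to zero as $N_0\to\infty$ by \eqref{eq:cond}. Take $N_0$ so large that $\Delta(N_0)\leq t_*/2$, with $t_*$ as in Lemma \ref{lem:compare}. On $\G$, the probability that a particle leaves $B_R$ in this time tends to zero with $\kappa$. Thus, uniformly in $x\in B_{R/8}$,
\begin{equation}\label{eq:sep}
\limsup_{\kappa\to0}\PP\Big(\G\cap\Big\{\sup_{x_1\leq s\leq x_1+t_*/2}|Y_s-Y_s'|<2^{-N_0-1}\Big\}\Big)\leq C'e^{-c'N_0},
\end{equation}
where the probability is over both the field and the noises.

\medskip\noindent\textbf{Separation forces dissipation.}
Let $\mathcal N$ be the event that $\D_{\kappa_i}(f,T)\to0$ for all the $2d$ data of the theorem. We have $u-u^J=\operatorname{div}\sum_{j>J}\Psi_j$, and almost surely
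\[
\Big\|\sum_{j>J}\Psi_j\Big\|_{L^\infty}\leq J^A\kappa^{9/8}=o(\kappa)
\]
for small $\kappa$. On $\mathcal N\cap\G$, Lemma \ref{lem:compare} therefore applies with $u^\kappa=u^J$. It shows that $\sup_{t\leq t_*}|\hat X_t-\hat X'_t|\to0$ in measure along $\kappa_i$.

In $B_R$, the first coordinates of $\hat X$ and $\hat X'$ increase at a speed between $1/2$ and $3/2$. So the times at which they reach a given plane $\{x_1=s\}$ differ by at most $2\sup_t|\hat X_t-\hat X_t'|$. It follows that
\[
\sup_{x_1\le s\le x_1+t_*/2}|Y_s-Y_s'|\to0
\]
in measure as well. Averaging \eqref{eq:sep} over $x\in B_{R/8}$, and using dominated convergence, we find $\PP(\mathcal N\cap\G)\leq C'e^{-c'N_0}$. As $N_0$ is arbitrarily large, $\PP(\mathcal N\cap\G)=0$.

Almost surely $u$ is not identically zero, so by \eqref{eq:cover} the event $\G$ holds for one of the countably many frames. Hence $\PP(\mathcal N)=0$. Taking a sequence $T\to0$ and using the monotonicity of $\D_\kappa$ in $T$ gives the statement for all $T$ at once. Non-uniqueness on a set of positive measure follows from Lemma \ref{lem:unique}. This proves the second part of Theorem \ref{thm:main}. \qed

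\end{document}
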